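# The scaling hypothesis for Smoluchowski's Brownian coagulation kernel, with and without injection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling hypothesis for Smoluchowski's coagulation equation with the Brownian kernel. Without a source, every solution of finite positive mass converges, after rescaling, to a unique self-similar profile. The corresponding statement holds for fat-tailed data. With a source, every finite-mass solution converges to a unique steady state at fixed sizes, and to the self-similar solution of Ferreira, Franco and Velázquez at large sizes. The proofs rest on an explicit Lyapunov functional for pairs of solutions.

## 1. Introduction

We study
$$\partial_t f(x)=\frac12\int_0^xK(x-y,y)f(x-y)f(y)\,dy-f(x)\int_0^\infty K(x,y)f(y)\,dy+\eta(x)\tag{1}$$
with Smoluchowski's original kernel
$$K(x,y)=(x^{1/3}+y^{1/3})(x^{-1/3}+y^{-1/3})=2+(x/y)^{1/3}+(y/x)^{1/3}.$$

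For $\eta=0$, the *scaling hypothesis* asserts that solutions approach a universal self-similar form. For this kernel it is the "self-preserving size distribution" of Friedlander and Wang [11]. For $\eta\neq0$, Ferreira, Franco and Velázquez [6], following [3], predict a steady state for $x\approx1$ and a different self-similar form for $x\approx t^2$. They note that their argument is formal, since it needs a uniqueness theorem for solutions with a flux of mass from the origin.

**Previous results without a source.**

- Menon and Pego [13] settled the problem for the solvable kernels $2$, $x+y$ and $xy$.
- For the Brownian kernel, self-similar profiles exist, both with finite mass [5, 10] and with fat tails [14].
- Uniqueness of profiles is known for sufficiently small perturbations of the constant kernel [15, 16, 17] and for the kernels $2(xy)^{-\alpha}$ [12].
- Cañizo and Throm [2] proved convergence for small bounded perturbations of the constant kernel.

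**Previous results with a source.**

- Steady states [7], self-similar solutions [6] and time-dependent flux solutions [9] exist for classes of kernels containing the Brownian one.
- Convergence to a steady state and uniqueness of the flux solution starting from zero are known for the constant kernel [4, 9].
- For some kernels, stationary constant-flux solutions are not unique [8].

To my knowledge, uniqueness of the profiles and convergence to them were open for the Brownian kernel in both settings. We prove both, with no smallness assumption. The argument uses the form of this kernel, and we make no claim about the whole class considered in [6].

We use the Bernstein transform, as in [13]. Weighted norms of differences of Laplace transforms appear in [1, 15]. The new ingredients are a solution-dependent weight and the positivity statement in Lemma 6. The final rescaling argument is the one proposed in [6, §2.3].

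## 2. Setting and results

Put
$$e_q(x)=1-e^{-qx},\qquad \omega(x)=\min(x^{1/3},x^{2/3}),\qquad D=q\,\partial_q .$$
Let $\mathcal M$ be the set of nonnegative measures $f$ on $(0,\infty)$ with $\int\omega\,df<\infty$. Convergence in $\mathcal M$ means narrow convergence of $\omega f$, that is, convergence against bounded continuous functions. For $q>0$ define
$$B_f(q)=\int e_q\,df,\qquad B_f^\pm(q)=\int x^{\pm1/3}e_q\,df,$$
$$Q_f(q)=\frac12\iint K(x,y)e_q(x)e_q(y)\,f(dx)f(dy)=B_f^2+B_f^+B_f^- .$$
These are finite and continuous on $\mathcal M$. The function $B_f$ determines $f$, since $B_f'$ is the Laplace transform of $xf$.

A *source* is a function $S(q)=jq+B_\eta(q)$, where $\eta$ is a nonnegative measure and $j\ge0$ is a flux of mass from the origin. We assume that the total injection rate $J=j+\int x\,d\eta$ is finite. Then $S(q)\le Jq$, and $S(q)/q\to J$ as $q\to0$.

**Definition.** A *solution* is a measurable family $(f_t)_{t>0}$ in $\mathcal M$, with $\int\omega\,df_t$ locally bounded on $(0,\infty)$, such that for every $q>0$
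$$\partial_tB_{f_t}(q)=S(q)-Q_{f_t}(q)\tag{2}$$
in time-integrated form. Its *initial value* is $B_0=\lim_{t\downarrow0}B_{f_t}$. This limit exists because $B_{f_t}-tS$ is nonincreasing. The solution has *initial datum* $f_0$ if $B_0=B_{f_0}$. It has *finite mass* if $B_0(q)\le Mq$ for some $M$.

Equation (2) is the weak form of (1) tested with $e_q$, because
$$e_q(x+y)-e_q(x)-e_q(y)=-e_q(x)e_q(y).$$
By cutting off $e_q$, it holds for ordinary weak solutions with locally bounded moments of orders $0$ and $1/3$. This includes the discrete equation. It also holds for the flux solutions of [6], for which $S(q)=q$. Lemma 5 gives existence for all the data considered below.

Let $R_{\lambda,\sigma}f$ be $\lambda$ times the image of $f$ under $x\mapsto x/\sigma$, so that $B_{R_{\lambda,\sigma}f}(q)=\lambda B_f(q/\sigma)$. If $f_t$ is a solution, then $R_{\lambda,\sigma}f_{\lambda t}$ is a solution with source $\lambda^2S(q/\sigma)$.

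Self-similar solutions $t^{-1-b}\phi(x/t^b)$ correspond to nonnegative solutions of the profile equation
$$\int_0^z\!\!\int_{z-x}^\infty xK(x,y)\phi(x)\phi(y)\,dy\,dx+(b-1)\int_0^zx\phi(x)\,dx=j+bz^2\phi(z)\quad\text{a.e.}\tag{3}$$
The case $(b,j)=(1,0)$ is the classical one. The case $(b,j)=(2,1)$ is the equation of [6].

**Theorem 1 (Lyapunov functional).** *Let $f,g$ be finite-mass solutions with the same source. Then*
$$\mathcal E(f_t,g_t)=\int_0^\infty\frac{(B_{f_t}-B_{g_t})^2}{B^+_{f_t}+B^+_{g_t}}\;\frac{dq}{q^{5/2}}\in[0,\infty]$$
*is nonincreasing in $t$, with the convention $0/0=0$. If $f$ and $g$ have the same initial value, then $f=g$.*

This functional is useful because of its scaling:
$$\mathcal E(R_{\lambda,\sigma}f,R_{\lambda,\sigma}g)=\lambda\sigma^{-7/6}\,\mathcal E(f,g).\tag{4}$$
It scales like a moment of order $7/6>1$, so monotonicity becomes decay in self-similar variables.

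**Theorem 2 (scaling hypothesis).** *Let $S=0$.*

**(a)** *For each $\rho\in(1/3,1]$, equation (3) with $(b,j)=(1/\rho,0)$ has exactly one nonnegative solution $\Phi_\rho$ with $B_{\Phi_\rho}(q)\sim q^\rho$ as $q\to0$. For $\rho=1$ this normalization means $\int x\Phi_1\,dx=1$.*

**(b)** *Let $f$ be a solution whose initial datum has mass $M=\int x\,df_0\in(0,\infty)$. For every continuous $\psi$ with $|\psi|\le C(1+x)$,*
$$\lim_{t\to\infty}t\int\psi\Big(\frac x{Mt}\Big)f_t(dx)=\int\psi\,\Phi_1\,dx .$$
*In particular, the number of clusters is asymptotic to $c_*/t$, where $c_*=\int\Phi_1\,dx$ is universal.*

**(c)** *If also $\int x^{5/4}df_0<\infty$, then for $t\ge1$*
$$\int_0^\infty\Big|tB_{f_t}\Big(\frac q{Mt}\Big)-B_{\Phi_1}(q)\Big|^2\frac{dq}{q^{19/6}}\le Ct^{-1/6}.$$

**(d)** *Let $f$ be a solution whose initial value $B_0$ is regularly varying at $0$ with index $\rho\in(1/3,1]$. Choose $\sigma(t)$ with $tB_0(1/\sigma(t))\to1$. For every continuous $\psi$ with $|\psi|\le C(1+x^{1/3})$,*
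$$\lim_{t\to\infty}t\int\psi\Big(\frac x{\sigma(t)}\Big)f_t(dx)=\int\psi\,\Phi_\rho\,dx .$$

Part (d) covers tails $f_0([x,\infty))\sim cx^{-\rho}$ with $1/3<\rho<1$. For such tails with $\rho\le1/3$, the collision rate $\int K(x,y)f_0(dy)$ is infinite. We do not claim that the rate in (c) is optimal.

**Theorem 3 (injection).**

**(a)** *Equation (3) with $(b,j)=(2,1)$ has exactly one nonnegative solution $\Psi$ of finite mass. Its mass is $1$.*

*Now let $S$ be any source with $J>0$, and let $f$ be any finite-mass solution.*

**(b)** *For every continuous $\psi$ with $|\psi|\le Cx$,*
$$\lim_{t\to\infty}t\int\psi\Big(\frac x{Jt^2}\Big)f_t(dx)=\int\psi\,\Psi\,dx .$$

**(c)** *There is exactly one stationary solution $\bar f\in\mathcal M$, and $f_t\to\bar f$ in $\mathcal M$.*

**(d)** *If $\eta=0$, then $\bar f=\sqrt{5J/(92\pi)}\;x^{-3/2}dx$. In general, $\bar f([x,\infty))\sim\sqrt{5J/(23\pi x)}$ as $x\to\infty$.*

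## 3. Elementary bounds and compactness

**Lemma 4.** *Let $0\neq f\in\mathcal M$, and write $B=B_f$ and $B^\pm=B_f^\pm$.*

**(a)** *Each $G\in\{B,B^+,B^-\}$ is positive and satisfies $0\le DG\le G$. Moreover $B^2\le B^+B^-$, and $B^-/B^+$ is nondecreasing.*

**(b)** *We have $f([x,\infty))\le2B(1/x)$. If $B(q)\le Aq^r$ for all $q>0$, then*
$$B^+\le C_rAq^{r-1/3}\quad\text{if }\tfrac13<r\le1,\qquad B^-\le C_rAq^{r+1/3}\quad\text{if }0\le r<\tfrac23 .$$

**(c)** *Every solution satisfies*
$$B_{f_t}\le\frac1{2t}+\sqrt{S/2},\qquad B_{f_t}\le B_0+tS,\qquad B_{f_t}\le\max\big(B_0,\sqrt{S/2}\big).$$

*Proof.* (a) We have $De_q(x)=\theta(qx)e_q(x)$, where $\theta(z)=z/(e^z-1)$ decreases from $1$ to $0$. This gives $0\le DG\le G$. Cauchy–Schwarz gives $B^2\le B^+B^-$. Finally,
$$B^+DB^--B^-DB^+=\frac12\iint[\theta(qx)-\theta(qy)]\Big[\Big(\frac yx\Big)^{1/3}-\Big(\frac xy\Big)^{1/3}\Big]e_q(x)e_q(y)\,df\,df\ge0 .$$

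(b) The first bound holds because $1-e^{-1}>1/2$. Insert it in
$$\int\psi\,df=\int_0^\infty\psi'(x)f([x,\infty))\,dx.$$
For $B^+$ take $\psi=x^{1/3}\min(qx,1)\ge x^{1/3}e_q$. For $B^-$ take $\psi=\min(qx^{2/3},q^{1/3})\ge x^{-1/3}e_q$.

(c) By (a), $2B^2\le Q\le2B^+B^-$. Hence $\partial_tB\le S-2B^2$, and ODE comparison gives the three bounds. ∎

**Lemma 5 (compactness and existence).** *Fix $A$, $J$ and $r\in(1/3,1]$.*

**(a)** *Let $f^n$ be solutions whose sources $S_n\le Jq$ converge pointwise to a source $S$. Suppose their initial values satisfy $B_0^n\le Aq^r$ on $(0,1]$. Then a subsequence converges in $\mathcal M$, for every $t>0$, to a solution with source $S$. If $B_0^n\to B_0$ pointwise, the limit has initial value $B_0$.*

**(b)** *A solution exists for every source and every initial value $B_0=mq+B_{f_0}$ with $m\geq0$, $f_0\ge0$ and $B_0\le Aq^r$ on $(0,1]$.*

*Proof.* (a) Note that $B_0^n\le Aq$ for $q\ge1$, by concavity. For $t\le T$, Lemma 4(b,c) gives, uniformly in $n$,
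$$f_t^n([x,\infty))\le\begin{cases}Cx^{-r},&x\ge1,\\ C\min(x^{-1},t^{-1})+Cx^{-1/2},&x\le1.\end{cases}$$
Summing over dyadic intervals shows that the measures $\omega f_t^n$ are bounded and tight, locally uniformly in $t>0$.

The integration used in Lemma 4(b) gives $B^+_{f^n_t}\le C$ and $B^-_{f^n_t}\le Ct^{-1/3}$ for bounded $q$. Hence $Q_{f^n_t}\le Ct^{-1/3}$. Together with $0\le DB\le B$, this makes the functions $B_{f^n_t}(q)$ bounded and equicontinuous on compact subsets of $\{t\ge0,\ q>0\}$.

Take a locally uniformly convergent subsequence. By tightness and injectivity of $f\mapsto B_f$, the measures $f_t^n$ converge in $\mathcal M$ for every $t>0$. Dominated convergence gives (2). Uniform convergence up to $t=0$ identifies the initial value.

(b) Use the kernel $K_n=\min(K,n)$ with $n\ge4$, the datum $f_0|_{[1/n,n]}+mn\delta_{1/n}$, and the source measure $\eta|_{[1/n,n]}+jn\delta_{1/n}$. For a bounded kernel, the standard Picard iteration gives a global nonnegative solution in finite measures.

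The corresponding collision term still lies between $2B^2$ and $2B^+B^-$, so all the estimates in (a) hold. The functions $K_n(x,y)e_q(x)e_q(y)/(\omega(x)\omega(y))$ are uniformly bounded and converge locally uniformly. We can therefore pass to the limit as in (a). ∎

Part (b) includes $B_0=q^\rho$ for $1/3<\rho\le1$. For $\rho<1$ this is the transform of a multiple of $x^{-1-\rho}dx$.

## 4. The positivity lemma

Call $v:(0,\infty)\to(0,\infty)$ *quasi-concave* if $v$ is nondecreasing and $v(q)/q$ is nonincreasing. Put
$$\|z\|_v^2=\int_0^\infty z(q)^2\,v(q)\,q^{-17/6}\,dq .$$

**Lemma 6.** *Let $v$ be quasi-concave. Let $h$ be a difference of two nonnegative measures that integrate $\min(x,x^{1/3})$, and put $u=B_h$ and $u^+=B_h^+$. If $\|u\|_v+\|Du\|_v<\infty$, then*
$$\int_0^\infty|uu^+|\,v\,q^{-5/2}dq\le C\big(\|u\|_v^2+\|Du\|_v^2\big)$$
*with an absolute constant $C$, and*
$$\int_0^\infty uu^+\,v\,q^{-5/2}dq\ge0 .$$

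*Proof.* **Step 1: a formula for $u^+$.** With $\kappa=1/(3\Gamma(2/3))$ we have
$$x^{1/3}=\kappa\int_0^\infty e_s(x)s^{-4/3}ds,\qquad e_se_q=e_s+e_q-e_{s+q}.\tag{5}$$
Define
$$X(q)=\int_0^1u(qs)s^{-4/3}ds,\qquad Y(q)=\int_1^\infty u(qs)s^{-7/3}ds,$$
$$Z(q)=\int_1^\infty[su(q)-u(qs)]\,n(s)\,ds,\qquad n(s)=(s-1)^{-4/3}-s^{-4/3}-\tfrac43s^{-7/3}.$$
Convexity of $s^{-4/3}$ gives $n\ge0$, and direct integration gives
$$\int_1^\infty(s-1)n(s)\,ds=\tfrac92-3=\tfrac32 .$$

If $h=\delta_x$, then (5) yields
$$\begin{aligned}\kappa^{-1}q^{1/3}u^+(q)&=\int_0^\infty[u(qs)+u(q)-u(q+qs)]\,s^{-4/3}ds\\&=X+3u+\int_1^\infty[u(q)-u(qs)]\big[(s-1)^{-4/3}-s^{-4/3}\big]ds .\end{aligned}$$
Writing the last bracket as $\frac43s^{-7/3}+n(s)$, we obtain
$$\kappa^{-1}q^{1/3}u^+=\tfrac52u+X-\tfrac43Y+Z.\tag{6}$$
For $h=\delta_x$, the integrands defining $X,Y,Z$ are nonnegative, and the three integrals are at most $C(q)\min(x,x^{1/3})$. Fubini's theorem therefore extends (6) to general $h$.

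**Step 2: bounds, and the sign of the $Z$ term.** Put $W=vq^{-11/6}$. Then $\|\cdot\|=\|\cdot\|_v$ is the norm of $L^2(W\,dq/q)$, and the integral in the lemma is the inner product $\langle u,q^{1/3}u^+\rangle$.

Since $v(q/s)\le\max(1,1/s)\,v(q)$, dilations satisfy
$$\|z(s\,\cdot)\|\le\max(s^{5/12},s^{11/12})\,\|z\|.\tag{7}$$
Minkowski's inequality then gives $\|X\|+\|Y\|\le C\|u\|$. For $s\ge1$,
$$\|u(s\,\cdot)-u\|\le\int_1^s\|(Du)(r\,\cdot)\|\,\frac{dr}r\le(s-1)\|Du\| .$$
Hence $\|Z\|\le\frac32(\|u\|+\|Du\|)$. With (6), this proves the first assertion.

By (7), $\langle u,su-u(s\,\cdot)\rangle\ge(s-s^{11/12})\|u\|^2\ge0$ for $s\ge1$. Thus $\langle u,Z\rangle\ge0$.

**Step 3: the remaining terms.** We subtract an exact derivative, as in the storage-function method of control theory [18]. From the definitions,
$$DX=\tfrac13X+u,\qquad DY=\tfrac43Y-u .$$
By quasi-concavity, $W$ is locally Lipschitz and $DW=-\mu W$, where $\frac56\le\mu(q)\le\frac{11}6$ almost everywhere. Set
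$$V=\tfrac12X^2-\tfrac12XY-\tfrac13Y^2 .$$
Then
$$DV=\tfrac13X^2-\tfrac56XY-\tfrac89Y^2+u\big(\tfrac32X+\tfrac16Y\big).$$
Completing the square in $u$ gives
$$u\big(\tfrac52u+X-\tfrac43Y\big)=(DV-\mu V)+\tfrac52\Big(u-\frac{X+3Y}{10}\Big)^2+H_\mu,\tag{8}$$
where
$$H_\mu=\Big(\frac\mu2-\frac13\Big)X^2+\Big(\frac56-\frac\mu2\Big)XY+\Big(\frac89-\frac\mu3\Big)Y^2-\frac{(X+3Y)^2}{40}.$$

The form $H_\mu$ is affine in $\mu$. At the two endpoints,
$$360\,H_{5/6}=21X^2+96XY+139Y^2,\qquad360\,H_{11/6}=201X^2-84XY+19Y^2 .$$
Both are positive definite, since $48^2<21\cdot139$ and $42^2<201\cdot19$. Hence $H_\mu\ge0$.

By Step 2, both $WV$ and $D(WV)=W(DV-\mu V)$ belong to $L^1(dq/q)$. Therefore $\int_0^\infty D(WV)\,dq/q=0$. Integrating (8) against $W\,dq/q$ gives
$$\langle u,\tfrac52u+X-\tfrac43Y\rangle\ge0.$$
Together with (6) and Step 2, this proves the lemma. ∎

## 5. The Lyapunov inequality

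**Lemma 7.** *For every solution and every $q>0$, the function $t\mapsto B^+_{f_t}(q)$ is locally Lipschitz, and*
$$\partial_tB^+_{f_t}\ge-2B_{f_t}B^+_{f_t}\quad\text{for a.e. }t.$$

*Proof.* Write $\Delta\psi=\psi(x+y)-\psi(x)-\psi(y)$ and take $\psi=x^{1/3}e_q$. We first justify, in time-integrated form, the identity
$$\partial_t\int\psi\,df_t=\int\psi\,d\eta+\frac12\iint K\,\Delta\psi\,df_t\,df_t.\tag{9}$$
By (2) and (5), it holds for
$$\psi_n=\kappa\, e_q\int_{1/n}^ne_s\,s^{-4/3}ds,$$
because the terms containing $j$ cancel. These functions increase to $\psi$, and $\psi\le q^{2/3}x$ is $\eta$-integrable.

Each $\psi_n$ is a product of two increasing concave functions vanishing at $0$. Hence
$$0\le x\psi_n'\le2\psi_n\le C\min(x^{4/3},x^{1/3}).$$
For $x\le y$ we have $K\le4(y/x)^{1/3}$ and $|\Delta\psi_n|\le\psi_n(x)+x\sup_{[y,2y]}\psi_n'$. Thus
$$K|\Delta\psi_n|\le C\big[y^{1/3}\min(x,1)+x^{2/3}\min(y^{2/3},y^{-1/3})\big]\le C\omega(x)\omega(y).$$
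Dominated convergence proves (9) and the Lipschitz property.

Now put $\alpha=x^{1/3}$, $\beta=y^{1/3}$ and $\gamma=(x+y)^{1/3}$. Since $0\le e_q\le1$ and $\gamma\ge\max(\alpha,\beta)$,
$$\begin{aligned}\Delta\psi&=(\gamma-\alpha)e_q(x)+(\gamma-\beta)e_q(y)-\gamma\,e_q(x)e_q(y)\\&\ge(\gamma-\alpha-\beta)\,e_q(x)e_q(y)\ \ge\ -\min(\alpha,\beta)\,e_q(x)e_q(y).\end{aligned}$$
Also
$$K\min(\alpha,\beta)=\frac{(\alpha+\beta)^2}{\max(\alpha,\beta)}\le2(\alpha+\beta).$$
Inserting these two bounds in (9) proves the lemma. ∎

For a pair $f,g\in\mathcal M$ we write from now on
$$u=B_{f-g},\qquad u^\pm=B^\pm_{f-g},\qquad\Sigma=B_{f+g},\qquad P=B^+_{f+g},\qquad N=B^-_{f+g}.$$
Then
$$2(Q_f-Q_g)=2\Sigma u+Nu^++Pu^-.\tag{10}$$
For $\varepsilon>0$ define
$$\mathcal E_\varepsilon=\int_0^\infty\frac{u^2}{\varepsilon+P}\,\frac{dq}{q^{5/2}},\qquad\mathcal D_\varepsilon=\int_0^\infty\frac{2\varepsilon\Sigma u^2}{(\varepsilon+P)^2}\,\frac{dq}{q^{5/2}} .$$

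To justify the integrations we also need
$$\mathcal I=\int_0^\infty I(q)\,q^{-17/6}dq,\qquad I=\frac NP\big(u^2+(Du)^2\big)+(u^-)^2+(Du^-)^2 .$$
By Lemma 4(a) we have $|u|,|Du|\le\Sigma$, as well as $|u^-|,|Du^-|\le N$ and $\Sigma^2\le NP$. Hence
$$I\le4N^2.\tag{11}$$

**Proposition 8.** *Let $f,g$ be solutions with the same source. Suppose that $\int_{t_0}^{t_1}\mathcal I(f_t,g_t)\,dt<\infty$, where $0\le t_0<t_1$.*

**(a)** *If $t_0>0$, then*
$$\mathcal E_\varepsilon(f_{t_1},g_{t_1})+\int_{t_0}^{t_1}\mathcal D_\varepsilon(f_t,g_t)\,dt\le\mathcal E_\varepsilon(f_{t_0},g_{t_0}).$$

**(b)** *If $t_0=0$ and $f,g$ have the same finite initial value, then $f_{t_1}=g_{t_1}$.*

*Proof.* Lemma 7 gives $\partial_tP\ge-2\Sigma P$. With (2) and (10), this yields, for each $q$ and almost every $t$,
$$\partial_t\frac{u^2}{\varepsilon+P}+\frac{2\varepsilon\Sigma u^2}{(\varepsilon+P)^2}\le-v_1uu^+-v_2uu^-,\tag{12}$$
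where
$$v_1=\frac N{\varepsilon+P},\qquad v_2=\frac P{\varepsilon+P}.$$

At times when $f_t+g_t=0$, the right side of (12) vanishes. At all other times, $v_1$ and $v_2$ are quasi-concave by Lemma 4(a). Indeed, $v_2$ and $v_1=(N/P)v_2$ are nondecreasing, while $N/q$, $P/q$ and $1/(\varepsilon+P)$ are nonincreasing.

Apply Lemma 6 twice:

- with $v_1$ and $h=f_t-g_t$;
- with $v_2$ and $h=x^{-1/3}(f_t-g_t)$, for which $B_h=u^-$ and $B_h^+=u$.

Since $v_1\le N/P$ and $v_2\le1$, we get for almost every $t$
$$\int_0^\infty\big(v_1|uu^+|+v_2|uu^-|\big)\frac{dq}{q^{5/2}}\le C\,\mathcal I,\qquad\int_0^\infty\big(v_1uu^++v_2uu^-\big)\frac{dq}{q^{5/2}}\ge0 .$$

Integrate (12) first in time and then against $q^{-5/2}dq$. The first bound justifies Fubini's theorem, and the second gives (a).

In case (b), $u^2/(\varepsilon+P)\le u^2/\varepsilon\to0$ as $t\downarrow0$, for each $q$. The same argument gives $\mathcal E_\varepsilon(f_{t_1},g_{t_1})=0$. ∎

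**Proof of Theorem 1.** For $t\le T$ and $r\in[1/2,1]$, Lemma 4(c) gives
$$\Sigma\le C\min(q,\,t^{-1}+\sqrt q\,)\le Ct^{r-1}q^r\qquad(q>0).$$
By Lemma 4(b), $N\le Ct^{r-1}q^{r+1/3}$ for $r=5/8$ and for $r=1/2$. In (11), use the first value for $q\le1/t$ and the second for $q\ge1/t$. This gives
$$\mathcal I(f_t,g_t)\le Ct^{-5/6},$$
which is integrable on $(0,T)$. Proposition 8(b) gives uniqueness. Proposition 8(a), with monotone convergence as $\varepsilon\downarrow0$, gives the monotonicity of $\mathcal E$. ∎

## 6. Uniqueness of profiles and steady states

**Proposition 9.** *For $\rho\in(1/3,1]$ there is exactly one solution with $S=0$ and $B_0=q^\rho$.*

*Proof.* Existence is given by Lemma 5. The class of such solutions is invariant under $f_t\mapsto R_{\lambda,\lambda^{1/\rho}}f_{\lambda t}$, and
$$\mathcal I(R_{\lambda,\sigma}f,R_{\lambda,\sigma}g)=\lambda^2\sigma^{-7/6}\,\mathcal I(f,g).$$
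It therefore suffices to prove $\mathcal I(f_1,g_1)\le C_\rho$ for all pairs in this class. Indeed, we then have $\mathcal I(f_t,g_t)\le C_\rho t^{7/(6\rho)-2}$, which is integrable at $0$, and Proposition 8(b) applies.

All constants below depend only on $\rho$. At time $1$ we have $\Sigma\le\min(2q^\rho,1)$, so $N\le Cq^{1/3}$. By (11), the range $q\ge1$ contributes at most $C$ to $\mathcal I$. Since $\frac{23}{12}-\frac{17}6>-1$, it remains to prove
$$I(q)\le Cq^{23/12}\qquad(q\le1).\tag{13}$$

If $\rho\ge5/8$, then $\Sigma\le2q^{5/8}$ for all $q$. Hence $N\le Cq^{23/24}$, and (11) gives (13).

Now let $1/3<\rho<5/8$. Lemma 4 gives $Q_{f_t}\le Cq^{2\rho}$ and $0\le DQ_{f_t}\le2Q_{f_t}$ for all $t$. Also
$$B_{f_1}=q^\rho-\int_0^1Q_{f_t}\,dt,$$
and the same statements hold for $g$. This has two consequences.

First, $\Sigma\ge2q^\rho-Cq^{2\rho}$. Since $\Sigma$ is nondecreasing, $\Sigma\ge cq^\rho$ on $(0,1]$. As $N\le Cq^{\rho+1/3}$, we obtain
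$$N/P\le N^2/\Sigma^2\le Cq^{2/3}\qquad(q\le1).$$

Second, since $2\rho>5/8$,
$$|u|+|Du|\le C\min(q^{2\rho},1)\le Cq^{5/8}\qquad(q>0).$$
These two estimates bound the first term of $I$ as required in (13).

For the other terms we use
$$u^-(q)=\frac{q^{1/3}}{\Gamma(1/3)}\int_0^\infty u(qs)\big[\mathbf 1_{s>1}(s-1)^{-2/3}-s^{-2/3}\big]ds .$$
The bracket is integrable and has integral zero, so for a point mass this identity reduces to the Gamma integral. Fubini's theorem extends it to the finite measures $f_1,g_1$.

The bracket is $O(s^{-5/3})$ at infinity, and $5/8<2/3$. We may thus differentiate under the integral, and we obtain $|u^-|+|Du^-|\le Cq^{23/24}$. This proves (13). ∎

**Proof of Theorems 2(a) and 3(a).** Integrate (3) against
$$k_q(z)=\int_0^qse^{-sz}ds=-\partial_z\big(e_q(z)/z\big)\ge0 .$$
By Tonelli's theorem and the symmetry of $K$, the four terms become $Q_\phi$, $(b-1)B_\phi$, $jq$ and $b(B_\phi-DB_\phi)$. So if $B_\phi$ is finite, (3) implies
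$$Q_\phi=jq+B_\phi-b\,DB_\phi.\tag{14}$$
In particular $Q_\phi$ is finite, and hence $\phi\in\mathcal M$.

Conversely, suppose that $\phi\in\mathcal M$ satisfies (14). By uniqueness of Laplace transforms, (3) holds as an identity of measures in $z$. This identity shows that $\phi$ has a density.

When $j=0$ or $b=2$, equation (14) says exactly that $t^{-1}B_\phi(t^bq)$ is the transform of a solution with source $jq$. In the setting of Theorem 2(a), its initial value is $q^\rho$ exactly when $B_\phi\sim q^\rho$ at $0$. In the setting of Theorem 3(a), finite mass of $\phi$ implies that its initial value is $0$. Uniqueness of the profiles now follows from Proposition 9 and Theorem 1.

For existence, let $F$ be the unique solution with $(B_0,S)=(q^\rho,0)$, or with $(B_0,S)=(0,q)$. The solution $R_{\lambda,\lambda^b}F_{\lambda t}$ has the same data, so it equals $F_t$. Thus $F$ is self-similar, and $F_1$ is the required profile.

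In the second case, Lemma 4 gives $B_\Psi\le\min(q,\sqrt q)$ and $Q_\Psi\le Cq^{2/3}q^{5/6}$. Dividing (14) by $q$ and letting $q\to0$ gives $\int x\Psi\,dx=1$. ∎

**Proposition 10.** *Each source with $J>0$ has at most one stationary solution in $\mathcal M$.*

*Proof.* Let $Q_f=Q_g=S$. Then $\Sigma\le C\sqrt q$, so $P\le Cq^{1/6}$ and $N\le Cq^{5/6}$. Put $\zeta=\min(q/N,1/P)$. By Lemma 4(a), the functions
$$v_1=\zeta N=\min(q,N/P),\qquad v_2=\zeta P=\min(qP/N,1)$$
are quasi-concave. Each of $\|u\|_{v_1}^2$, $\|Du\|_{v_1}^2$, $\|u^-\|_{v_2}^2$ and $\|Du^-\|_{v_2}^2$ is at most
$$\int_0^\infty\zeta PN^2q^{-17/6}dq\le C\int_0^\infty\min(q^{-5/6},q^{-7/6})\,dq<\infty .$$

Multiply (10) by $\zeta uq^{-5/2}$, integrate, and apply Lemma 6 twice as in Proposition 8. This gives $\int\zeta\Sigma u^2q^{-5/2}dq\le0$, so $u=0$. ∎

## 7. Long-time behaviour

**Proof of Theorem 2(d).** Put $f^\lambda_t=R_{\lambda,\sigma(\lambda)}f_{\lambda t}$. As $\lambda\to\infty$, the initial values $\lambda B_0(q/\sigma(\lambda))$ converge to $q^\rho$.

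Fix $r\in(1/3,\rho)$. Potter's bound for regularly varying functions gives $B_0(q\delta)\le2q^rB_0(\delta)$ for $q\le1$ and small $\delta$. So Lemma 5 applies. By Proposition 9, every subsequential limit is the self-similar solution $F$ with $F_1=\Phi_\rho$. Hence $f_t^\lambda\to F_t$ in $\mathcal M$ for every $t>0$.

It remains to exclude a concentration of the number of clusters at $x=0$. Let
$$m_\pm(t)=\int x^{\pm1/3}df_t^\lambda,\qquad L(t,q)=\int e^{-qx}df^\lambda_t .$$
By (2) and Lemma 4(c), $\int_{1/2}^1Q_{f^\lambda_t}(q)\,dt\le1$. Letting $q\to\infty$ gives $\int_{1/2}^1m_+m_-\,dt\le1$.

We have
$$L(t,q)=\lim_{p\to\infty}\big[B_{f_t^\lambda}(p)-B_{f_t^\lambda}(q)\big].$$
Since $Q$ is nondecreasing in $q$, this is nonincreasing in $t$. Also $L(t,q)\le q^{-1/3}m_-(t)$. Therefore
$$L(1,q)\int_{1/2}^1m_+\,dt\le q^{-1/3}.$$

By Fatou's lemma,
$$\liminf_{\lambda\to\infty}\int_{1/2}^1m_+\,dt\ge\int_{1/2}^1\!\int\omega\,dF_t\,dt>0.$$
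Taking $q=1/\delta$ gives $f_1^\lambda((0,\delta])\le C\delta^{1/3}$ for all large $\lambda$. Hence $(1+x^{1/3})f_1^\lambda\to(1+x^{1/3})\Phi_\rho$ narrowly, which is the claim. ∎

**Proof of Theorem 2(b).** Here $B_0(q)\sim Mq$, so (d) applies with $\rho=1$ and $\sigma(t)=Mt$. The measures $xR_{t,Mt}f_t$ have total mass at most $1$. They converge vaguely to the probability measure $x\Phi_1dx$, so they also converge narrowly. ∎

**Proof of Theorem 2(c).** After applying $R_{1,M}$, we may assume $M=1$. Let $F$ be the self-similar solution with profile $\Phi_1$. Both $f$ and $F$ satisfy $B\le\min(q,\sqrt{q/t})$, so $Q\le Ct^{-1/2}q^{3/2}$ by Lemma 4. For the pair $(f_1,F_1)$ we obtain
$$|u(q)|\le\int(qx-e_q(x))\,f_0(dx)+Cq^{3/2},\qquad|u|\le1,\qquad P\ge c\min(q,1).$$

The norm of $q\mapsto qx-e_q(x)$ in $L^2(q^{-7/2}dq)$ is a finite constant times $x^{5/4}$. Minkowski's inequality therefore gives $\mathcal E(f_1,F_1)<\infty$. By (4) and Theorem 1,
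$$\mathcal E(R_{t,t}f_t,\Phi_1)=t^{-1/6}\mathcal E(f_t,F_t)\le t^{-1/6}\mathcal E(f_1,F_1).$$
Since $x^{1/3}e_q(x)\le q^{2/3}x$, the denominator in the left-hand functional is at most $2q^{2/3}$. This proves (c). ∎

**Proof of Theorem 3(b).** The solutions $R_{\lambda,J\lambda^2}f_{\lambda t}$ have sources bounded by $q$ and converging to $q$. Their initial values are at most $Mq/(J\lambda)$, which tends to $0$. By Lemma 5 and Theorem 1, they converge to the unique solution with $(B_0,S)=(0,q)$.

At time $1$ this says that $R_{\lambda,J\lambda^2}f_\lambda\to\Psi$ in $\mathcal M$. The first moments are at most $1+M/(J\lambda)$, and $\Psi$ has mass $1$. So the mass distributions converge narrowly. ∎

**Proof of Theorem 3(c).** Let $t_n\to\infty$. By Lemma 4(c),
$$B_{f_{t_n}}\le\max\big(Mq,\sqrt{Jq/2}\big).$$
By Lemma 5 with $r=1/2$, a subsequence of the solutions $f_{t_n+t}$ converges to a solution $G_t$ with source $S$.

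Fix $\tau>0$. Both $f_t$ and $f_{t+\tau}$ are finite-mass solutions, so Proposition 8 applies to them, as in the proof of Theorem 1. At $t=1$ this pair satisfies $\Sigma\le C\min(q,\sqrt q)$, so $\mathcal E_1(f_1,f_{1+\tau})<\infty$. Consequently
$$\int_1^\infty\mathcal D_1(f_t,f_{t+\tau})\,dt<\infty .$$

Fatou's lemma gives $\int_0^\infty\mathcal D_1(G_t,G_{t+\tau})\,dt=0$. Since $\Sigma\ge|u|$ and the transforms are continuous, $G_t=G_{t+\tau}$ for all $t$. As $\tau$ is arbitrary, $G$ is stationary.

So a stationary solution $\bar f$ exists, and it is unique by Proposition 10. Every subsequential limit equals $\bar f$, and hence $f_t\to\bar f$. ∎

**Proof of Theorem 3(d).** For $0<r<1$ we have $\int_0^\infty e_q(x)x^{-1-r}dx=\Gamma(1-r)q^r/r$. Hence $f=cx^{-3/2}dx$ satisfies
$$Q_f=c^2\Big(4\pi+\frac{36}5\,\Gamma\big(\tfrac16\big)\Gamma\big(\tfrac56\big)\Big)q=\frac{92\pi}5\,c^2q .$$
With $c=\sqrt{5J/(92\pi)}$, this is the unique stationary solution for the source $Jq$.

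For a general source, $R_{\lambda,\lambda^2}\bar f$ is stationary with source $\lambda^2S(q/\lambda^2)$, which converges to $Jq$. Its transform is at most $\sqrt{Jq/2}$. By Lemma 5 and Proposition 10, it converges in $\mathcal M$ to $cx^{-3/2}dx$. The limit has no atoms, so
$$\lambda\,\bar f([\lambda^2,\infty))\longrightarrow2c=\sqrt{5J/(23\pi)} .\qquad∎$$
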